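\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcl}{\mathcal{L}}
\newcommand{\mcd}{\mathcal{D}}
\newcommand{\mcr}{\mathcal{R}}
\newcommand{\mcn}{\mathcal{N}}
\newcommand{\mcg}{\mathcal{G}}
\newcommand{\mcb}{\mathcal{B}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\real}[1]{[\![#1]\!]}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}{Hypothesis}
\numberwithin{equation}{section}

\begin{document}
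\begin{center}
{\Large\bfseries Generic selection of pulled fronts near the onset of instability}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the spreading of localized perturbations of a weakly unstable equilibrium in general reaction-diffusion systems. After a supercritical pitchfork or Turing bifurcation, solutions from an open and dense set of small steep initial data converge to a pulled front, with Bramson's logarithmic delay. In the Turing case the front leaves behind rolls with the wavenumber predicted by Dee and Langer. After a supercritical Hopf bifurcation we obtain the front position in all cases, and convergence under a condition on the Landau coefficient. Near transcritical and saddle-node bifurcations we obtain convergence from compactly supported data whose critical component is nonnegative. The method also proves front selection in the Swift--Hohenberg equation for every positive value of the parameter. The proofs combine weighted energy estimates with a reflection argument in the leading edge.
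\end{abstract}

\section{Introduction}
When a homogeneous state of an extended system becomes unstable, a localized disturbance grows and spreads behind a pair of fronts. The \emph{marginal stability conjecture} \cite{DL,vS} predicts that these fronts are \emph{pulled} after a supercritical bifurcation: their speed $c_*$, decay rate $\eta_*$ and frequency $\omega_*$ are determined by the linearization about the unstable state. Matched asymptotics \cite{EvS,ESvS} place the right front within a bounded distance of
\begin{equation}\label{e:sigma}
\sigma(t)=c_*t-\frac{3}{2\eta_*}\log t .
\end{equation}

For the Fisher--KPP equation this holds for all nontrivial nonnegative compactly supported data \cite{Br,HNRR,NRR}. Without a comparison principle, Avery and Scheel \cite{AS} and Avery \cite{AvSys} proved that a marginally stable front is selected in a local sense. For each $\eps>0$ there is an open set of data close to the front, some of which vanish for large $x$, whose solutions eventually stay $\eps$-close to the front in the frame \eqref{e:sigma}. Our starting point is \cite{Av}, where Avery, building on \cite{KR}, verified the hypotheses of that theorem near transcritical, saddle-node and supercritical pitchfork bifurcations.

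These results do not cover a small perturbation of the unstable state, which is far from any front, and they do not cover pattern-forming fronts. For the latter, selection has been proved in the pushed case \cite{ACR}. In the pulled regime there are results on existence \cite{CE86,EW} and stability (see \cite{ACRS} and its references), and upper bounds on the speed \cite{CE,ESvS}. The review \cite{AHS} lists selection as open even for the Swift--Hohenberg and Ginzburg--Landau equations.

We consider reaction-diffusion systems
\begin{equation}\label{e:RD}
u_t=Du_{xx}+f(u;\mu),\qquad u(x,t)\in\R^n,\quad x\in\R,
\end{equation}
where $f$ is smooth, $f(0;\mu)=0$, and the eigenvalues of $D$ have positive real part. Let $\mathcal X$ be the space of \emph{steep} data, with norm
\[
\|u_0\|_{L^\infty}+\int_0^\infty(1+x)e^{\eta_*x}|u_0(x)|\,dx,
\]
and let $\mcb=\{u_0\in\mathcal X:\|u_0\|_{L^\infty}<r_0\}$. The following statement summarizes our results.

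\begin{thm}\label{t:main}
Suppose that $u=0$ loses stability in a nondegenerate bifurcation at $\mu=0$, and let $\mu>0$ be small.
\begin{enumerate}[a)]
\item Let the bifurcation be a supercritical pitchfork, Turing or Hopf bifurcation. For some $r_0>0$ independent of $\mu$, all data in $\mcb$ give global solutions. There is a continuous scalar function $\alpha$ on $\mcb$, nonzero on an open dense set, such that the following holds for every $L$.
\begin{itemize}
\item If $\alpha(u_0)\ne0$, the leading edge is located at $\sigma(t)+\rmO(1)$. Moreover, $u$ converges uniformly on $x\ge\sigma(t)-L$ to a pulled front, with position and phase determined by $\alpha(u_0)$. In the Hopf case, convergence is asserted when the Landau coefficient satisfies $|\Im\gamma|<\sqrt3\,\Re\gamma$.
\item If $\alpha(u_0)=0$, then $u\to0$ uniformly on $x\ge\sigma(t)-L$.
\end{itemize}
In the Turing case, the wake of the front consists of steady rolls with wavenumber $\omega_*/c_*$.
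\item Let the bifurcation be transcritical, or a saddle-node written relative to its unstable branch. Let $\phi$ be continuous and compactly supported, with a nonnegative, nontrivial component along the suitably oriented neutral eigenvector. For $\mu<\mu_0(\phi)$, the solution with datum $\mu\phi(\sqrt\mu\,x)$ converges to a pulled front in the same sense.
\end{enumerate}
\end{thm}

The set $\{\alpha\neq0\}$ contains all small nonzero multiples of any bounded compactly supported function that excites the marginal mode; see \eqref{e:small}. The condition $\alpha\ne0$ cannot be dropped, even for nonzero compactly supported data (Remark \ref{r:zero}). We do not describe the solution far behind the interface. In the Hopf case we do not identify the wake, and we leave convergence open when $|\Im\gamma|\ge\sqrt3\,\Re\gamma$. Incoherent fronts are expected for some parameter values \cite{ESvS}.

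The description of the leading edge by a heat equation with a Dirichlet condition comes from \cite{EvS,HNRR,NRR}. Exponentially weighted $L^2$ estimates were used to bound speeds in \cite{CE,ESvS}. Mode filters and global bounds near onset go back to Schneider \cite{Sch1,Sch2}. The constant $\sqrt3$ is the classical monotonicity threshold of the cubic Ginzburg--Landau nonlinearity \cite{OY}. Our main new step is to show that energy estimates determine the solution up to the interface and force uniqueness of the front.

Section \ref{s:sel} proves a selection theorem under three hypotheses. Section \ref{s:energy} sets up energy estimates near onset, which are used in Sections \ref{s:osc}--\ref{s:trans} to treat each bifurcation. Section \ref{s:SH} treats the Swift--Hohenberg equation.

\section{Front selection through dissipation}\label{s:sel}
We write $\|\cdot\|$ for the $L^2$ norm and $\langle x\rangle=(1+|x|^2)^{1/2}$. Consider
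\begin{equation}\label{e:gen}
u_t=P(\partial_x)u+N(u).
\end{equation}
Here $P$ is a real matrix polynomial of degree $2m$, and $(-1)^m$ times its leading coefficient has spectrum in $\{\Re\lambda<0\}$. The derivative $N'$ is locally Lipschitz, $N(0)=0$ and $N'(0)=0$.

\begin{hyp}[Linear spreading speed]\label{h:lin}
There are $c_*,\eta_*>0$ and $k_*,\omega_*\in\R$, with either $\omega_*\ne0$ (oscillatory case) or $k_*=\omega_*=0$ (steady case), such that the matrices
\[
\mcl(k)=P(ik-\eta_*)+c_*(ik-\eta_*),\qquad k\in\R,
\]
have spectrum in $\{\Re\lambda<0\}$, except for an algebraically simple eigenvalue $i\omega_*$ at $k_*$ and its conjugate at $-k_*$. The eigenvalue $i\omega_*$ continues as $\Lambda(k)=i\omega_*-d(k-k_*)^2+\rmO(|k-k_*|^3)$, with $\Re d>0$.
\end{hyp}

Let $\ev(k)$ and $\ell(k)$ be smooth right and left eigenvectors with $\ell\ev=1$, and let $\ev_*,\ell_*$ be their values at $k_*$. Put $\nu_*=-\eta_*+ik_*$ and $\Theta(\xi,t)=k_*\xi+\omega_*t$. In the oscillatory case let $\K=\C$ and $\real z=z+\bar z$. In the steady case let $\K=\R$ and $\real z=\Re z$, and choose $\ev(-k)=\overline{\ev(k)}$.

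The \emph{marginal modes} are the functions $\real{\beta e^{ik_*\xi}\ev_*}$, $\beta\in\K$. The norm of such a mode on any unit interval is comparable to $|\beta|$. We measure the deviation from these modes by
\[
\mcd(z)=\inf\big\{\|a'\|^2+\|z-\real{ae^{ik_*\xi}\ev_*}\|^2:\ a\in H^1_{\rm loc}(\R,\K)\big\}.
\]
This is a continuous quadratic form on $L^2$. The Cauchy--Schwarz inequality for $a'$ gives
\begin{equation}\label{e:poinc}
\|z\|_{L^2(j,j+1)}\le C\|z\|_{L^2(j',j'+1)}+C\langle j-j'\rangle^{1/2}\mcd(z)^{1/2}.
\end{equation}

Solutions written as $u(\xi,t)$ are taken in the frame $\xi=x-c_*t$. Let $\psi_R(\xi)=\operatorname{sech}(\xi/R)$. We call a pair $(u,\tilde u)$ of bounded solutions \emph{dissipative} if there are $C_0,R_0$ such that, for all $R\ge R_0$ and $\xi_0\in\R$, the function $z=\psi_R(\xi-\xi_0)e^{\eta_*\xi}(u-\tilde u)$ satisfies
\begin{equation}\label{e:diss}
\|z(t_2)\|^2+\int_{t_1}^{t_2}\mcd(z)\,dt\le C_0\|z(t_1)\|^2\qquad\text{whenever }0\le t_2-t_1\le R^2 .
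\end{equation}

\begin{hyp}[Dissipation]\label{h:diss}
There are $r_0,M>0$ such that every $u_0\in\mcb$ gives a global solution with $|u|\le M$. The pair $(u,0)$ is dissipative, with constants independent of $u_0$.
\end{hyp}

A \emph{critical front with coefficient} $\beta\in\K$ is a solution $q$, defined for all $t\in\R$, such that $|q|\le M$ and
\[
e^{\eta_*\xi}q(\xi,t)=\xi\real{\beta e^{i\Theta}\ev_*}+\rmO(\log\xi)\qquad\text{as }\xi\to\infty,\text{ uniformly in }t .
\]
The translate $q(\xi+s,t+\tau)$ has coefficient $\beta e^{\nu_*s+i\omega_*\tau}$.

\begin{hyp}[Contraction, for a given $\beta\ne0$]\label{h:contr}
If critical fronts with coefficient $\beta$ exist, then one of them, $\tilde q$, forms a dissipative pair $(q,\tilde q)$ with every other such front $q$.
\end{hyp}

\begin{thm}\label{t:sel}
Assume Hypotheses \ref{h:lin} and \ref{h:diss}. There is a continuous function $\alpha:\mcb\to\K$ with the following properties.
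\begin{enumerate}[i)]
\item The set $\{\alpha\ne0\}$ is open and dense in $\mcb$. For bounded, compactly supported $\phi$, as $\eps\to0^+$,
\begin{equation}\label{e:small}
\alpha(\eps\phi)=\frac{\eps\log(1/\eps)}{2\sqrt\pi\,d^{3/2}\eta_*}\big(\phi_*+o(1)\big),\qquad \phi_*=\int e^{-\nu_*x}\ell_*\phi(x)\,dx .
\end{equation}
\item If $\alpha(u_0)\ne0$, then $\sup\{x:|u(x,t)|\ge\eps\}=\sigma(t)+\rmO(1)$ for each small $\eps>0$. If $\alpha(u_0)=0$, then $u\to0$ uniformly on $x\ge\sigma(t)-L$, for every $L$.
\item Suppose $\alpha=\alpha(u_0)\ne0$ and Hypothesis \ref{h:contr} holds for $\beta=\alpha$. For each $\beta$ of the form $\alpha e^{\nu_*s+i\omega_*\tau}$ there is exactly one critical front $q_\beta$ with coefficient $\beta$. It is stationary in the steady case and has period $2\pi/|\omega_*|$ in $t$ otherwise. For every $L$,
\begin{equation}\label{e:conv}
\lim_{t\to\infty}\ \sup_{x\ge\sigma(t)-L}\big|u(x,t)-q_{\alpha t^{-3/2}}(x-c_*t,t)\big|=0 .
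\end{equation}
\end{enumerate}
\end{thm}

The front in \eqref{e:conv} is $q_\alpha$, shifted in space by $s(t):=-\frac{3}{2\eta_*}\log t$ and, in the oscillatory case, in time by $k_*s(t)/\omega_*$. For the Fisher--KPP equation, a refined form of \eqref{e:small} is proved in \cite{MRR}.

We now prove Theorem \ref{t:sel}. For two solutions bounded by $M$, the function $w=e^{\eta_*\xi}(u-\tilde u)$ solves
\[
w_t=\mcl w+F,\qquad F=e^{\eta_*\xi}\big(N(u)-N(\tilde u)\big),
\]
with $|w|\le Ce^{\eta_*\xi}$ and $|F|\le C(|u|+|\tilde u|)|w|$. Set
\[
\Phi(t)=\|\langle\xi\rangle^2F(t)\|_{L^1}+\|w(t)\|_{L^2(\R_-)} .
\]
If $|u|+|\tilde u|\le Ce^{-\eta_*\xi/2}$, then \eqref{e:poinc} with $j'=-L$ gives
\begin{equation}\label{e:Phi}
\Phi\le CL^4\big(\mcd(\psi_Rw)^{1/2}+e^{-\eta_*L}\big),\qquad 1\le L\le R,
\end{equation}
for all large $R$, including $R=\infty$ with $\psi_\infty=1$.

Let $\chi$ be a smooth cutoff near $k_*$, even about $k_*$, on whose support $\Re\Lambda\le-c(k-k_*)^2$. By Hypothesis \ref{h:lin}, the kernel of $e^{t\mcl}$ is
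\begin{equation}\label{e:G}
G(t,\xi)=\frac1{2\pi}\real{{\textstyle\int} e^{ik\xi+t\Lambda}\chi\,\ev\ell\,dk}+\int e^{ik\xi}\,\rmO\big(e^{-ct(1+k^2)}\big)\,dk .
\end{equation}

We exploit the smallness of $w$ on the left through a reflection. For $\xi>0$, let $(\mcr w)(\xi)$ be the value at $\xi$ of the marginal mode closest to $w$ in $L^2(-\xi-1,-\xi)$. Then $\mcr$ is linear, it reproduces marginal modes, and $|\mcr w(\xi)|\le C\|w\|_{L^2(-\xi-1,-\xi)}$.

\begin{lemma}\label{l:K}
The kernel $K(t,\xi,y)$ of $(1-\mcr)e^{t\mcl}$ satisfies, for $t,\xi>0$ and $y\in\R$,
\begin{gather*}
\|K(t,\cdot,y)\|_{L^2(\R_+)}\le C\langle y\rangle t^{-3/4},\qquad \|K(t,\xi,\cdot)\|\le C\langle\xi\rangle t^{-3/4},\\
|K(t,\xi,y)|\le C\langle y\rangle\min\big(t^{-1/2},t^{-1},\langle\xi\rangle t^{-3/2}\big).
\end{gather*}
\end{lemma}
\begin{proof}
For $t\le1$ use $\|G\|\le Ct^{-1/4}$ and $|G|\le Ct^{-1/2}$. For $t\ge1$ write
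\[
G=\real{e^{i\Theta}\Gamma\,\ev_*\ell_*}+G_1,\qquad \Gamma(t,\xi)=(4\pi dt)^{-1/2}e^{-\xi^2/(4dt)} .
\]
Apart from the exponentially small term in \eqref{e:G}, $G_1$ comes from a symbol in $\kappa=k-k_*$ which is $\rmO(|\kappa|e^{-ct\kappa^2})$ and has even part $\rmO(\kappa^2e^{-ct\kappa^2})$. Hence $\|G_1\|\le Ct^{-3/4}$ and $|G_1|\le C\min(t^{-1},\langle\xi\rangle t^{-3/2})$, which suffices for this term. Since $\mcr$ reproduces marginal modes, the Gaussian term contributes at most
\[
C\int_0^1|\Gamma(t,\xi-y)-\Gamma(t,\xi+y+y')|\,dy' .
\]
Now use $\|\Gamma_\xi\|\le Ct^{-3/4}$, $|\Gamma_\xi|\le Ct^{-1}$ and $|\Gamma(t,x_1)-\Gamma(t,x_2)|\le C|x_1^2-x_2^2|t^{-3/2}$.
\end{proof}

In the next two propositions, $u_0\in\mcb$ and $\tilde u=0$.

\begin{prop}\label{p:decay}
Let $n_1=1+\|\langle\xi\rangle w_0\|_{L^1}$. For $T\ge2$,
\[
\|w(T)\|\le Cn_1T^{-3/4},\qquad\int_T^\infty\Phi\,dt\le Cn_1T^{-1/5},\qquad\int_0^\infty\Phi\,dt\le Cn_1^{5/6}.
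\]
The constant depends on $u_0$ only through an upper bound for $\|w_0\|_{L^1}$.
\end{prop}
\begin{proof}
Since $|F|\le C|w|$, smoothing gives $\|w(t)\|\le Ct^{-1/4}$ for $t\le1$. Letting $R\to\infty$, we obtain \eqref{e:diss} for $z=w$ and all $0<t_1\le t_2$. Smoothing again gives $|w|\le C(1+t^{-1/2})$. As $|F|\le Ce^{\eta_*\xi}|u|^{3/2}$, we get
\begin{equation}\label{e:Fdom}
|F|\le C(1+t^{-3/4})e^{-\eta_*|\xi|/2}.
\end{equation}
In particular, $J(T):=\int_0^T\Phi\,dt\le CT$.

Write $w=(1-\mcr)w+\mcr w$ on $\R_+$. Duhamel's formula and Lemma \ref{l:K} give
\[
\|w(t)\|\le C\Phi(t)+Cn_1t^{-3/4}+C\int_0^t(t-t')^{-3/4}\Phi(t')\,dt' .
\]
Averaging over $[T/2,T]$ and using \eqref{e:diss}, we find $\|w(T)\|\le CT^{-3/4}(n_1+J(T))$. Next apply \eqref{e:Phi} with $L=C\log T$, and \eqref{e:diss} on $[T,2T]$. This gives
\[
J(2T)-J(T)\le CT^{1/2}(\log T)^4\|w(T)\|+CT^{-1}\le CT^{-1/5}\big(n_1+J(T)\big).
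\]
The product $\prod_j(1+C2^{-j/5})$ converges, so $J(\infty)\le Cn_1$. The first two bounds follow. The third follows from $J(\infty)\le CT+Cn_1T^{-1/5}$ with $T=2n_1^{5/6}$.
\end{proof}

We regard the datum as a source at $t=0$, included in the time integrals below, and define
\[
h(\kappa,t)=e^{-i\omega_*t}\ell(k_*+\kappa)\int e^{-i(k_*+\kappa)\xi}\big(w_0\delta_{t=0}+F\big)\,d\xi,
\qquad
\alpha=\frac{i}{2\sqrt\pi\,d^{3/2}}\int_0^\infty\partial_\kappa h(0,t)\,dt .
\]
By dominated convergence, $e^{-i\omega_*t}(\ell\hat w)(k_*+\kappa/\sqrt t,t)$ tends to $e^{-d\kappa^2}\int_0^\infty h(0,t')\,dt'$. Since $\|w(t)\|=o(t^{-1/4})$, Fatou's lemma shows that
\begin{equation}\label{e:mass}
\int_0^\infty h(0,t)\,dt=0 .
\end{equation}

To reach the interface we descend from large to small scales, as in Campanato's regularity theory. For a pair defined on $(t_-,0]$, where $t_-\ge-\infty$, extend $\Phi$ by zero to $t\le t_-$ and put
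\[
m(R)=R^{-2}\int_{-R^2}^0\Phi\,dt,\qquad \Sigma(R)=\sum_{j\ge1}2^{-j}m(2^jR).
\]

\begin{lemma}\label{l:scale}
Let the pair be dissipative, $R\ge\max(R_0,1)$ and $t_-<-2R^2$. Suppose that, for $\xi>0$ and $-2R^2\le t\le0$,
\[
\Big|(1-\mcr)w(\xi,t)-\int_{t_-}^t\!\int K(t-t',\xi,y)F(y,t')\,dy\,dt'\Big|\le A\langle\xi\rangle .
\]
Then
\[
\|\psi_Rw(0)\|+\Big(\int_{-R^2}^0\mcd(\psi_Rw)\,dt\Big)^{1/2}\le C\big(AR^{3/2}+R^{1/2}\Sigma(R)\big).
\]
\end{lemma}
\begin{proof}
By Lemma \ref{l:K},
\[
\|\psi_Rw(t)\|\le CAR^{3/2}+C\Phi(t)+C\int_0^\infty\min(\tau^{-3/4},R^{3/2}\tau^{-3/2})\,\Phi(t-\tau)\,d\tau .
\]
The mean of the right side over $[-2R^2,-R^2]$ is at most $C(AR^{3/2}+R^{1/2}\Sigma(R))$. Apply \eqref{e:diss} twice, starting at a time where the mean is not exceeded.
\end{proof}

\begin{prop}\label{p:inter}
For large $t_0$, $s=s(t_0)$ and $\xi\ge0$, we have $|u(s+\xi,t_0)|\le C\langle\xi\rangle e^{-\eta_*\xi}$ and
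\[
e^{\eta_*\xi}u(s+\xi,t_0)=\xi\real{\alpha e^{i\Theta(s+\xi,t_0)}\ev_*}+\rmO\big(\log(2+\xi)\big)+o(1).
\]
The $\rmO$-term is uniform in $t_0$, and $o(1)\to0$ as $t_0\to\infty$, locally uniformly in $\xi$.
\end{prop}
\begin{proof}
\emph{Early sources.} Let $w^{\rm e}$ be the part of Duhamel's formula coming from times in $[0,t_0/4]$, and let $t\in[t_0/2,t_0]$. By \eqref{e:G},
\[
w^{\rm e}=\real{e^{i\Theta}\big(a\,\ev_*-ia_\xi\,\ev'(k_*)\big)}+\rmO(t^{-3/2}),\qquad
\hat a(\kappa)=\chi\int_0^{t_0/4}e^{(t-t')(\Lambda-i\omega_*)}h(\kappa,t')\,dt',
\]
where $\chi$ and $\Lambda$ are evaluated at $k_*+\kappa$. Split $a=a_0+a_1$, where $a_0=\int_0^{t_0/4}\Gamma(t-t',\xi)h(0,t')\,dt'$ is even in $\xi$. By \eqref{e:mass} and Proposition \ref{p:decay},
\[
|\partial_\xi^2a_0|\le Ct^{-3/2}\Big|\int_0^{t_0/4}h(0,t')\,dt'\Big|+Ct^{-5/2}\int_0^{t_0/4}t'\Phi\,dt'\le Ct^{-3/2-1/5}.
\]
For $0\le y\le1$, evenness gives $|a_0(s+\xi)-a_0(s-\xi-y)|\le C\langle\xi\rangle t^{-3/2-1/5}\log t$. The same bound holds for $\partial_\xi a_0$ at these two points.

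Next, $|\hat a_1|\le C|\kappa|e^{-ct\kappa^2}$, so $|\partial_\xi a_1|\le Ct^{-3/2}$. The times $t'\ge\sqrt t$ contribute $\rmO(t^{-1/10}|\kappa|e^{-ct\kappa^2})$ to $\hat a_1$. For the other times, replace $t-t'$ by $t$ in $\hat a_1$, expand $h$ to first order in $\kappa$, and use \eqref{e:mass}. We obtain
\[
\hat a_1=\kappa e^{-dt\kappa^2}\int_0^\infty\partial_\kappa h(0,t')\,dt'+o(1)|\kappa|e^{-ct\kappa^2}.
\]
Thus $t^{3/2}\partial_\xi a_1\to\alpha/2$ uniformly for $|\xi|\le t^{1/4}$. It follows that $t_0^{3/2}(1-\mcr)[w^{\rm e}(s+\cdot,t)]$ is $\rmO(\langle\xi\rangle)$. At $t=t_0$ it equals $\xi\real{\alpha e^{i\Theta(s+\xi,t_0)}\ev_*}+\rmO(1)+o(1)$.

\emph{Late sources.} Now let $w,F,\Phi$ refer to the translate $u(s+\xi,t_0+t)$, and let $t_-=-3t_0/4$. The new $w$ is the translate of the old one multiplied by $t_0^{3/2}$. By the first step, Lemma \ref{l:scale} applies with $A=C$ when $R\le\sqrt{t_0}/2$. We have $|F|\le Ce^{\eta_*\xi}$ and $|F|\le Ce^{-\eta_*\xi/2}|w|^{3/2}$. For large $R$, including $R=\infty$, these bounds and \eqref{e:poinc} with $j'=0$ yield
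\begin{equation}\label{e:Phi2}
\Phi\le C\big(1+\mcd(\psi_Rw)\big)^{3/4}.
\end{equation}

We claim that $m(R)\le C_1R^{3/4}$ for all $R\ge R_1$, with $C_1$ and $R_1$ independent of $t_0$. Proposition \ref{p:decay} and \eqref{e:diss} give $\int_{t_-}^0\mcd(w)\,dt\le Ct_0^{3/2}$. By \eqref{e:Phi2} and H\"older's inequality, the claim holds for $R\ge\sqrt{t_0}/2$ if $C_1$ is large. If it holds at all scales $2^jR$, $j\ge1$, then Lemma \ref{l:scale} and \eqref{e:Phi2} give
\[
m(R)\le C\big(R^{1/2}+C_1R^{1/4}\big)^{3/2}.
\]
This is at most $C_1R^{3/4}$ when $C_1\ge3C$ and $R\ge C_1^4$. The claim follows by downward induction.

Lemma \ref{l:scale} at $R=R_1$ now bounds $\|\psi_{R_1}w(0)\|$, so $\Phi(0)\le C$ by \eqref{e:Phi2}. The same holds with $t_0$ replaced by any time in $[t_0/4,t_0]$, and $s$ varies by a bounded amount on that interval. Hence $\Phi\le C$ on $[t_-,0]$. By Lemma \ref{l:K}, the late sources contribute at most
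\[
C\int_0^\infty\min\big(\tau^{-1/2},\tau^{-1},\langle\xi\rangle\tau^{-3/2}\big)\,d\tau\le C\log(2+\xi)
\]
to $(1-\mcr)w(\xi,0)$. Finally, $\mcr w$ is bounded.
\end{proof}

\begin{remark}\label{r:unif}
The proofs of Propositions \ref{p:decay} and \ref{p:inter} use only $\eta_*,M,C_0,R_0$, the Lipschitz constant of $N'$, and the bounds on the symbols in \eqref{e:G}. Their conclusions, including the $o(1)$ term, are uniform over families in which these quantities and $\|\langle\xi\rangle^2w_0\|_{L^1}$ are controlled uniformly.
\end{remark}

\begin{prop}\label{p:liou}
Two critical fronts with the same coefficient, possibly zero, coincide if they form a dissipative pair.
\end{prop}
\begin{proof}
Their weighted difference $w$ is $\rmO(\log(2+\xi))$ on $\R_+$, and $\Phi$ is bounded. We first check that $(1-\mcr)e^{\tau\mcl}w(t-\tau)\to0$ pointwise as $\tau\to\infty$. By Lemma \ref{l:K}, the region $y\le\tau^{5/4}$ contributes $\rmO(\tau^{-3/4}\tau^{5/8}\log\tau)$. The rest is handled by the standard bound $|G(\tau,\xi)|\le Ce^{C\tau-|\xi|}$ for $\tau\geq1$.

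Lemma \ref{l:scale} therefore applies with $t_-=-\infty$ and $A=0$. Together with \eqref{e:Phi} for $L=C\log R$, it gives
\[
m(R)\le CR^{-1/2}(\log R)^4\,\Sigma(R)+CR^{-1}.
\]
Starting from $m\le C$, we get $m\le CR^{-1/3}$ and then $m\le CR^{-2/3}$. The lemma now yields $\|\psi_Rw(0)\|\le CR^{-1/6}$, so $w(0)=0$. The same argument applies at every time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sel}]
i) Write $\alpha=\alpha_{\rm lin}+\alpha_{\rm nl}$ for the contributions of $w_0$ and $F$. Then
\[
\alpha_{\rm lin}=\frac1{2\sqrt\pi\,d^{3/2}}\int e^{-ik_*\xi}\big(\xi\ell_*+i\ell'(k_*)\big)w_0\,d\xi,\qquad|\alpha_{\rm nl}|\le Cn_1^{5/6}.
\]
On sets where $n_1$ is bounded, $\alpha_{\rm nl}$ is continuous with respect to the $L^1$ norm of $w_0$. This follows from continuous dependence on bounded time intervals, \eqref{e:Fdom}, and the tail bound in Proposition \ref{p:decay}. In particular, $\alpha$ is continuous.

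For density, suppose $\alpha(u_0)=0$, and add $\eps L^{-1}e^{-\eta_*L}\phi(\cdot-L)$ to $u_0$, where $\phi_*\ne0$. This perturbation is $\rmO(\eps)$ in $\mathcal X$. As $L\to\infty$, the change in $\alpha_{\rm nl}$ tends to zero, while the modulus of the change in $\alpha_{\rm lin}$ has a positive limit.

For \eqref{e:small}, let $\eps=e^{-\eta_*L}$. The datum $\eps\phi(\cdot-L)$ has $\|w_0\|_{L^1}$ independent of $L$, and $n_1=\rmO(L)$. For this datum,
\[
2\sqrt\pi\,d^{3/2}\alpha=e^{-ik_*L}L\phi_*+\rmO(L^{5/6}).
\]
By \eqref{e:mass}, translating the datum back multiplies $\alpha$ by $e^{\nu_*L}$.

ii) and iii) The statement on level sets follows directly from Proposition \ref{p:inter}. Let $t_j\to\infty$. Along a subsequence, $\beta_j=\alpha e^{i\Theta(s(t_j),t_j)}$ converges to some $\beta$, and $u(s(t_j)+\xi,t_j+t)$ converges locally uniformly to a solution $q$ defined for all $t$. By Proposition \ref{p:inter}, $q$ is a critical front with coefficient $\beta$, and the convergence at $t=0$ is uniform on $\xi\ge-L$.

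The pair $(q,0)$ is dissipative, by dominated convergence. If $\alpha=0$, Proposition \ref{p:liou} therefore gives $q=0$. In case iii), translates of $q$ give existence of the fronts, and Proposition \ref{p:liou} gives uniqueness. Uniqueness implies periodicity or stationarity. Finally,
\[
q_{\alpha t_j^{-3/2}}(s(t_j)+\xi,t_j)=q_{\beta_j}(\xi,0)\to q_\beta(\xi,0)
\]
uniformly, which proves \eqref{e:conv}.
\end{proof}

\begin{remark}\label{r:zero}
There are arbitrarily small nonzero $u_0\in C_c^\infty$ with $\alpha(u_0)=0$. Choose a subspace $E\subset C_c^\infty$ that $\phi\mapsto\phi_*$ maps isomorphically onto $\K$. By \eqref{e:small}, $\alpha$ has nonzero degree on a small sphere in $E$. It must therefore vanish on a hemisphere, in a space of one more dimension, bounded by this sphere.
\end{remark}

\section{Energy estimates near onset}\label{s:energy}
We return to \eqref{e:RD}, with $P(\nu;\mu)=D\nu^2+f_u(0;\mu)$ and
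\[
N(u)=B_2(u,u)+B_3(u,u,u)+\rmO(|u|^4),
\]
where the forms $B_j$ are symmetric. We assume that $P(ik;0)$ has spectrum in $\{\Re\lambda<0\}$ for all real $k$, except for an algebraically simple eigenvalue $i\omega_0$ at $k_0$ and its conjugate at $-k_0$. Here $k_0,\omega_0\ge0$ and $k_0\omega_0=0$. We also assume that this eigenvalue continues as
\[
\lambda(ik_0+\nu;\mu)=i\omega_0+\lambda_1\mu+d_0\nu^2+\rmO(\mu^2+|\mu\nu|+|\nu|^3),\qquad \Re\lambda_1>0,\quad\Re d_0>0 .
\]
The Turing case is $k_0>0$, the Hopf case is $\omega_0>0$, and the steady case is $k_0=\omega_0=0$. Let $\ev_0,\ell_0$ be the corresponding eigenvectors, with $\ell_0\ev_0=1$, chosen real if $\omega_0=0$. Nearby eigenvectors are normalized by $\ell_0\ev=\ell\ev=1$.

\begin{lemma}\label{l:lin}
For small $\mu>0$, Hypothesis \ref{h:lin} holds, and the bounds in \eqref{e:G} are uniform in $\mu$. Moreover,
\[
c_*=2\Big(\frac{\mu\,\Re\lambda_1}{\Re(1/d_0)}\Big)^{1/2}+\rmO(\mu),\qquad\nu_*=ik_0-\frac{c_*}{2d_0}+\rmO(\mu).
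\]
In the Turing case, $\omega_*/c_*=k_0+\rmO(\mu)$.
\end{lemma}
\begin{proof}
We solve $\partial_\nu\lambda+c=0$ and $\Re(\lambda+c\nu)=0$. With $\nu=ik_0+\sqrt\mu\,\tilde\nu$ and $c=\sqrt\mu\,\tilde c$, these equations become
\[
2d_0\tilde\nu+\tilde c=\rmO(\sqrt\mu),\qquad\Re(\lambda_1+d_0\tilde\nu^2+\tilde c\tilde\nu)=\rmO(\sqrt\mu).
\]
The implicit function theorem gives $c_*$, $\nu_*$ and $i\omega_*=\lambda(\nu_*)+c_*\nu_*$. In the steady case $\nu_*$ is real, by uniqueness. In the Turing case $d_0$ and $\lambda_1$ are real, which gives the expansion of $\omega_*$. On a fixed neighborhood of $k_0$, the function $\Re\Lambda$ is uniformly concave, with maximum zero at $k_*$. The remaining spectrum, apart from the conjugate branch, is uniformly stable by continuity and parabolicity.
\end{proof}

We choose three small parameters in order: $\delta$, then $r$, then $\mu$, with $\sqrt\mu+\eta_*\le r\le\delta$. Constants $c,C$ are independent of all three, while $C_\delta$ may depend on $\delta$. We use two kinds of weights:
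\begin{align*}
\text{(W1)}&\quad\Psi=e^{\eta_*\xi}\psi_R(\xi-\xi_0),&&R\ge2/\eta_*;\\
\text{(W2)}&\quad\Psi=\psi_R(\xi-\xi_0),&&1/r\le R\le1/\eta_* .
\end{align*}
In both cases $\vartheta=\Psi'/\Psi-\eta_*$ satisfies $|\vartheta|\le2/R$ and $|\vartheta'|\le R^{-2}$.

Let $u,\tilde u$ be solutions bounded by $r$ on $[0,T]$, where $T\le rR^2$. Suppose that $z=\Psi(u-\tilde u)$ is initially in $L^2$. Then $z_t=\mcl z+F+g$, where from now on
\[
F=\Psi\big(N(u)-N(\tilde u)\big),\qquad g=-\vartheta\big(2D(\partial_\xi-\eta_*)+c_*\big)z+(\vartheta^2-\vartheta')Dz .
\]
Extend $u,\tilde u,F,g$ by zero outside $[0,T]$. Extend $z$ by zero for $t<0$ and by $e^{(t-T)\mcl}z(T)$ for $t>T$. Thus
\[
(\partial_t-\mcl)z=H:=F+g+z(0)\delta_{t=0}.
\]
Norms without a time argument are now taken in $L^2(\R^2)$, and $\rmO_2(\cdot)$ denotes a bound in that norm. Put $S=\sup_t\|z(t)\|\le C\sup_{[0,T]}\|z(t)\|$. The basic parabolic estimate $\int_0^T\|z(t)\|_{H^1}^2dt\le C(1+T)S^2$ gives $\|g\|\le C\sqrt r\,S$.

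We filter in both space and time. Write $X=(\xi,t)$, $p=(k,\omega)$, $p_0=(k_0,\omega_0)$ and $p_*=(k_*,\omega_*)$, and identify symbols with Fourier multipliers. Let $\chi_\delta(p)$ be a fixed smooth cutoff function of $|p-p_0|/\delta$, equal to one on $[0,1]$ and zero beyond $2$. Define
\[
a=\chi_\delta\ell(k)z,\qquad b=(\chi_\delta\ell(k))^*a,\qquad z_c=\real{\ev(k)a},\qquad z_s=z-z_c .
\]
If $\Pi$ is the symbol of $z\mapsto z_c$, then
\begin{equation}\label{e:split}
a_t=\Lambda(k)a+\chi_\delta\ell H,\qquad z_s=\sG H,\qquad\sG=(1-\Pi)(i\omega-\mcl(k))^{-1}.
\end{equation}
The symbol $\sG$ is smooth because $\chi_\delta=1$ near $p_*$. It differs from the damped parabolic symbol $(i\omega+1-\mcl(k))^{-1}$ by a symbol that is integrable together with all its derivatives. Hence its kernel is integrable against every polynomial, and its $L^1_\xi$ norm at time $t$ is at most $C_\delta\langle t\rangle^{-3}$.

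In each of the following sections we choose a quantity $\mcn$ with
\[
\|(|u|+|\tilde u|)z\|\le\mcn\le C_\delta\langle T\rangle^{1/2}S .
\]
Set $\mcg=\|(\partial_\xi-ik_*)a\|$ and $Y=S+\mcg+\mcn$. We call a term \emph{negligible} if it is bounded by
\[
(C\delta+C_\delta\sqrt r)Y^2+C_\delta\|z(0)\|Y .
\]

\begin{lemma}\label{l:energy}
We have
\begin{equation}\label{e:Y}
\big\||p-p_*|a\big\|+\|z_s\|+\|z-\real{a\ev_*}\|_{L^2_tH^1_\xi}+\|b-a\bar\ell_*^{\,T}\|\le C_\delta Y .
\end{equation}
Suppose that, on every time interval of length at most $rR^2$,
\begin{equation}\label{e:key}
\Re\langle F,b\rangle\le-c\mcn^2+\text{negligible terms}.
\end{equation}
Then $\delta$ and $r$ can be fixed so that $z$ satisfies \eqref{e:diss} for all small $\mu$, with $\int_{t_1}^{t_2}\!\int|u|^2|z|^2$ added on the left. The constant $C_0$ is independent of $\mu$, $R$ and $\xi_0$.
\end{lemma}
\begin{proof}
Multiply the first equation of \eqref{e:split} by $\bar a$, and integrate up to time $T$ and up to time $\infty$. Since $H=0$ for $t>T$, we have $\int_T^\infty\|\chi_\delta\ell H(t)\|\,dt\le C_\delta(\sqrt rS+\|z(0)\|)$. Hence $\mcg$ is finite and
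\begin{equation}\label{e:en}
c\big(\|a(T)\|^2+\mcg^2\big)\le\Re\langle F+g,b\rangle+\text{negligible terms}.
\end{equation}
The equations \eqref{e:split} also give $\|(\partial_t-i\omega_*)a\|+\|z_s\|_{L^2_tH^1_\xi}\le C_\delta Y$, by Plancherel's theorem. Freezing symbols at $p_*$ then proves \eqref{e:Y}. The kernel bounds give $\|z_s(T)\|\le C_\delta(\sqrt rS+\|z(0)\|)$, so we may replace $a(T)$ by $z(T)$ in \eqref{e:en}.

We check that $\langle g,b\rangle$ is negligible. Use \eqref{e:Y} and the fact that the $L^2$ norms of $a$ and $b$ on $\R\times[0,T]$ are at most $C\sqrt r\,RS$. Up to negligible terms, $\langle g,b\rangle$ equals
\[
-\int_0^T\!\!\int\vartheta\,\bar a\,\ell_*\real{a(2D\nu_*+c_*)\ev_*} .
\]
The coefficient of $|a|^2$ is proportional to $\Lambda'(k_*)=0$. In the oscillatory case there remains a multiple of the conjugate of $\int_0^T\!\int\vartheta a^2$. We write
\[
2ik_*a^2=\partial_\xi(a^2)-2a(\partial_\xi-ik_*)a
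\]
in the Turing case, and use the analogous identity in $t$ in the Hopf case. Integration by parts bounds the integral by $CrS^2+C_\delta\sqrt r\,SY$, which is negligible.

Under \eqref{e:key}, we conclude that $\|z(T)\|^2+\mcg^2+\mcn^2$ is negligible. Take the supremum over all shorter intervals $[0,T']$, and choose first $\delta$ and then $r$ small. This gives $Y\le C_\delta\|z(0)\|$. By \eqref{e:Y}, $\int\mcd(z)\,dt\le C_\delta Y^2$. Iterating $\lceil1/r\rceil$ times proves the claim.
\end{proof}

\begin{lemma}\label{l:bound}
Suppose \eqref{e:key} holds for $\tilde u=0$ and both kinds of weights. Then Hypothesis \ref{h:diss} holds with $M=r$ and with $r_0$ independent of $\mu$. Moreover, solutions $q$ that are bounded by $r$ for all $t\in\R$ satisfy $\|q\|_{L^\infty}=o(\mu^{1/4})$, uniformly as $\mu\to0$.
\end{lemma}
\begin{proof}
Use (W2), and put $E(t)=R\sup_{\xi_0}\|\Psi u(t)\|^2$. As long as $|u|\le r$, Lemma \ref{l:energy} and the inequality $\|\Psi u(t)\|^4\le2R\int\Psi^2|u|^4d\xi$ give
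\[
E(t+\tau)\le C_0E(t)\quad(0\le\tau\le R^2),\qquad E(t+R^2)^2\le2C_0^3E(t).
\]
If $\|u_0\|_{L^\infty}<1/R$, then $E(0)\le2$, and hence $E\le2C_0^4$. Smoothing over unit time intervals gives $|u|\le CC_0^2R^{-1/2}$. Fix $R$ so large that this is less than $r/2$, and let $r_0=1/R$. The solution is then global and bounded by $r$. Dissipativity follows from (W1).

For $q$, take $R=1/\eta_*$ and iterate from $t=-\infty$ to obtain $E\le2C_0^4$ again. Thus $\mu^{-1/4}q$ is uniformly bounded. As $\mu\to0$, any local limit of its translates solves $v_t=P(\partial_\xi;0)v$ for all $t\in\R$ and is bounded in $L^2(\R)$. The norm of this semigroup from $L^2$ to $L^\infty$ tends to zero, so every such limit vanishes.
\end{proof}

\section{Turing and Hopf bifurcations}\label{s:osc}
Let $p_0\ne0$. At $\mu=0$, define
\begin{gather*}
h_0=-P(0)^{-1}B_2(\ev_0,\bar\ev_0),\qquad h_2=\big(2i\omega_0-P(2ik_0)\big)^{-1}B_2(\ev_0,\ev_0),\\
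\gamma_0=\ell_0B_2(\ev_0,h_0),\qquad\gamma_2=\ell_0B_2(\bar\ev_0,h_2),\qquad\gamma_3=\ell_0B_3(\ev_0,\ev_0,\bar\ev_0).
\end{gather*}
The Landau coefficient is $\gamma=-(4\gamma_0+2\gamma_2+3\gamma_3)$. It is real in the Turing case. We assume that the bifurcation is supercritical, that is, $\Re\gamma>0$.

\begin{thm}\label{t:osc}
For small $\mu>0$, system \eqref{e:RD} satisfies Hypotheses \ref{h:lin} and \ref{h:diss}. If $|\Im\gamma|<\sqrt3\,\Re\gamma$, and in particular in the Turing case, it satisfies Hypothesis \ref{h:contr} for every $\beta\ne0$.
\end{thm}
\begin{proof}
We prove \eqref{e:key} for both kinds of weights, when $\tilde u=0$ or $|\gamma|<2\Re\gamma$. By Section \ref{s:energy}, this suffices. Set
\[
\sM(X)=\sup_{X'}\langle\delta(X-X')\rangle^{-3}(|u|+|\tilde u|)(X')\le2r,\qquad\mcn=\|\sM z\|,\qquad\theta=\langle t\rangle^{-3}+\langle t-T\rangle^{-3}.
\]
We have $\sM(X)\le C\langle\delta(X-X')\rangle^3\sM(X')$, and our filters have Schwartz kernels at scale $1/\delta$. They are therefore bounded, uniformly in $\delta$, in the norms $\sup|\cdot|/\sM$, $\sup|\cdot|/\sM^2$, $\|\sM\,\cdot\|$ and $\|\cdot\|$. For the same reason, on functions with spectrum within $\rmO(\delta)$ of a point, a uniformly smooth symbol can be replaced by its value at that point and at $\mu=0$, with relative error $\rmO(\delta)$ in each of these norms.

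\emph{Step 1: expansion of $u$.} Apply the construction \eqref{e:split} to $u$, with $\eta_*$ replaced by $0$ in $\mcl$. The source is now $N(u)+u(0)\delta_{t=0}-u(T)\delta_{t=T}$. Let $U$ be the resulting amplitude. Then $|U|\le C\sM$ and $u=u_c+u_s$, where
\[
u_c=\real{U\ev_0}+\rmO(\delta\sM),\qquad|u_s|\le C_\delta(\sM^2+r\theta).
\]
Hence $N(u)=B_2(u_c,u_c)+\rmO(C_\delta r(\sM^2+\theta))$. The quadratic term has spectrum near $0$ and $\pm2p_0$, where the symbol $\sG$ does not depend on $\delta$. Therefore
\begin{equation}\label{e:us}
u_s=\real{h_2U^2+h_0|U|^2}+\rmO\big((\delta+C_\delta r)\sM^2+C_\delta r\theta\big).
\end{equation}
The same holds for $\tilde u$, with amplitude $\tilde U$. Put $V=U+\tilde U$ and $\Delta=U-\tilde U$.

Let $\rho=\delta^2\langle\delta X\rangle^{-6}$. Then $|u_c|^2\le C\rho*|U|^2$ and $|u_s|\le C_\delta r(\sM+\theta)$. Insert these bounds in the definition of $\sM$ and absorb the term $C_\delta r\sM$. We get
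\[
\sM^2\le C\rho*(|V|^2+|\Delta|^2)+C_\delta r^2\theta^2 .
\]
By \eqref{e:Y}, $\mcn\le C\|\sM a\|+C_\delta rY$ and $\big\||a|(\cdot+X')-|a|\big\|\le C_\delta|X'|Y$. Since $\rho$ has a finite second moment, we conclude that
\begin{equation}\label{e:Nlow}
\mcn^2\le C\iint(|V|^2+|\Delta|^2)|a|^2+C_\delta r^2Y^2 .
\end{equation}

\emph{Step 2: the resonant terms.} With $v=u+\tilde u$, we have
\begin{align*}
F={}&B_2(v_c,z_c)+B_2(v_c,z_s)+B_2(v_s,z)\\
&+\tfrac34B_3(v,v,z)+\tfrac14B_3(u-\tilde u,u-\tilde u,z)+\rmO(r\sM^2|z|).
\end{align*}
The first term is orthogonal to $b$, because their spectra are disjoint. The other terms are $\rmO_2(C_\delta rY)$, so \eqref{e:split} gives
\[
z_s=\real{h_2Va+h_0\bar Va}+\rmO_2\big(\delta\mcn+C_\delta(\sqrt rY+\|z(0)\|)\big).
\]
Insert this and \eqref{e:us} in the remaining terms of $F$. Then replace the factors $v_c$, $v$, $u-\tilde u$ and $z$ by $\real{V\ev_0}$, $\real{V\ev_0}$, $\real{\Delta\ev_0}$ and $\real{a\ev_0}$. Since $\|\sM b\|\le C\mcn$, all errors in $\langle F,b\rangle$ are negligible. Of the resulting cubic monomials, only those with spectrum near $p_0$ pair with $b$. In these we replace $b$ by $a\bar\ell_0^{\,T}$. Up to negligible terms, $\langle F,b\rangle=\iint\bar a\,\mathsf T$, where
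\begin{align*}
\mathsf T={}&\gamma_2|V|^2a+\gamma_0V(\bar Va+V\bar a)+\tfrac12\gamma_2(V^2+\Delta^2)\bar a+\gamma_0(|V|^2+|\Delta|^2)a\\
&+\tfrac34\gamma_3(2|V|^2a+V^2\bar a)+\tfrac14\gamma_3(2|\Delta|^2a+\Delta^2\bar a)\\
={}&-\tfrac14\gamma\big(2|V|^2a+V^2\bar a+|\Delta|^2a\big)+\big(\tfrac12\gamma_2+\tfrac14\gamma_3\big)\Delta(\Delta\bar a-\bar\Delta a).
\end{align*}

\emph{Step 3: alignment of phases.} We claim that
\begin{equation}\label{e:phase}
\|\Delta\bar a-\bar\Delta a\|\le(C\delta+C_\delta r)Y .
\end{equation}
Let $\mathsf k$ be the kernel of $\chi_\delta\ell_0$, and let $y=u-\tilde u$. Within the allowed error we may replace $\Delta$ by $\mathsf k*y$ and $a$ by $\mathsf k*(\Psi y)$. Here we use that the part of $\sM z$ in $t>T$ is $\rmO_2(C_\delta rS)$. The function $\Delta\bar a-\bar\Delta a$ then becomes
\[
\iint\mathsf k(X-X')y(X')\,\overline{\mathsf k(X-X'')y(X'')}\,\big(\Psi(X'')-\Psi(X')\big)\,dX'dX'' .
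\]
Since $|\Psi(X'')-\Psi(X')|\le Cr|X'-X''|(\Psi(X')+\Psi(X''))$, its norm is at most $Cr\delta^{-1}\mcn$. This proves \eqref{e:phase}.

The last term of $\mathsf T$ therefore contributes negligibly. If $\tilde u=0$, then $V=\Delta=U$, and \eqref{e:phase} reduces $\bar a\,\mathsf T$ to $-\gamma|U|^2|a|^2$. In general, the real part of the main term of $\bar a\,\mathsf T$ is at most
\[
-\tfrac14\big((2\Re\gamma-|\gamma|)|V|^2+\Re\gamma\,|\Delta|^2\big)|a|^2 .
\]
In both cases \eqref{e:key} follows from \eqref{e:Nlow}.
\end{proof}

We next identify the selected pattern. From here to the end of the section, $\delta$ and $r$ are fixed and constants may depend on them.

\begin{prop}\label{p:wake}
In the Turing case, let $q$ be a critical front with nonzero coefficient, and let $k_s=\omega_*/c_*$. For small $\mu$, every local limit of $q(\xi_j+\cdot,t_j)$ with $\xi_j\to-\infty$ is a translate of the steady roll solution
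\[
2\sqrt{\lambda_1\mu/\gamma}\,\cos(k_sx)\,\ev_0+\rmO(\mu)
\]
of period $2\pi/k_s$.
\end{prop}
\begin{proof}
Let $u(x,t)=q(x-c_*t,t)$ and $\eps=\|q\|_{L^\infty}$. By Lemma \ref{l:bound}, $\eps^2=o(c_*)$. As $q$ is periodic, $u$ is a function on the cylinder $\R^2/\mathbb Z(2\pi/k_s,2\pi/\omega_*)$. Apply \eqref{e:split} in the laboratory frame, with $P(ik)$ in place of $\mcl(k)$:
\[
u=\real{\ev(k)U}+\sG N(u),\qquad U_t=\lambda(ik)U+\chi_\delta\ell N(u).
\]
By the contraction principle, the first equation determines a small $u$ from any $U=\rmO(\eps)$ with spectrum in the support of $\chi_\delta$. The dependence is Lipschitz in each norm $\sup_X\langle X-X_0\rangle^{-3}|\cdot|$, where now $X=(x,t)$. Since $\chi_\delta B_2(u_c,u_c)=0$, the map $U\mapsto\chi_\delta\ell N(u)$ has Lipschitz constant $C\eps^2$ in these norms. By translation and reflection symmetry, it sends $Ae^{ik_sx}$ to $\varrho(|A|)Ae^{ik_sx}$, with $\varrho$ real.

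Put $W=e^{-ik_sx}U$. Comparing $U$ with $W(X_0)e^{ik_sx}$ at each point $X_0$ gives
\begin{equation}\label{e:W}
W_t=\lambda(ik_s+\partial_x)W+\varrho(|W|)W+\mathcal E,\qquad|\mathcal E|^2\le C\eps^4\,\langle X\rangle^{-4}*|\nabla_{x,t}W|^2 .
\end{equation}
Here we used that $W$ has compact spectrum, so that a weighted supremum of $|\nabla W|^2$ is bounded by the corresponding weighted mean.

Let $\Omega_j$ be the part $|x-c_*t|<j$ of the cylinder. We apply Plancherel's theorem to $1_{\Omega_j}W$, filtered by a cutoff of width $\rmO(\delta)$ that equals one on the spectrum of $W$. All kernels involved have finite first moments. Truncation therefore causes errors, all denoted $E_j$, that are bounded in $j$ and tend to zero if $W\to0$ at both ends of the cylinder.

The frequencies that occur satisfy $\omega+c_*k\in c_*k_s\mathbb Z$ and $|k|\le k_s/2$, so $|\omega|\ge c_*|k|$. Hence
\[
\int_{\Omega_j}|W_x|^2\le c_*^{-2}\int_{\Omega_j}|W_t|^2+E_j .
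\]
Multiply \eqref{e:W} by $\bar W_t$, take real parts and integrate. Since $\lambda(ik)$ and $\varrho$ are real, the first two terms on the right contribute only errors $E_j$. Thus
\[
\int_{\Omega_j}|W_t|^2\le C\eps^4c_*^{-2}\int_{\Omega_j}|W_t|^2+E_j .
\]
For small $\mu$ this shows that $W_t$ is square integrable on the cylinder. Hence $W_t$ and $u_t$ tend to zero as $\xi\to-\infty$, and all limits are steady with period $2\pi/k_s$.

Since $k_s=k_0+\rmO(\mu)$, the standard Lyapunov--Schmidt reduction shows that the small steady states with this period are $0$ and the circle of rolls. The set of limits is connected. If it were $\{0\}$, then $E_j\to0$ and $W_t\equiv0$. Then $u$ would be steady, periodic in $x$ and decaying, hence zero, which is a contradiction.
\end{proof}

\begin{corollary}
Theorem \ref{t:main}a) holds for Turing and Hopf bifurcations.
\end{corollary}

\begin{remark}
The Ginzburg--Landau equation $A_t=d_0A_{xx}+A-\gamma|A|^2A$ becomes a system near a Hopf bifurcation under $u=\sqrt\mu\,e^{it}A(\sqrt\mu\,x,\mu t)$. As $r_0$ is independent of $\mu$, the conclusions hold for this equation without any smallness assumption on the data.
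\end{remark}

\section{Supercritical pitchfork bifurcation}\label{s:pitch}
Let $p_0=0$, and evaluate the following coefficients at $\mu=0$. In the \emph{transcritical} case $\ell_0B_2(\ev_0,\ev_0)\ne0$. We scale $\ev_0$ so that this number is $-1$, and set $\gamma=1$ and $j=2$. In the \emph{supercritical pitchfork} case $\ell_0B_2(\ev_0,\ev_0)=0$. We set $j=3$ and assume
\[
\gamma:=-\ell_0\big(2B_2(\ev_0,h_0)+B_3(\ev_0,\ev_0,\ev_0)\big)>0,\qquad\text{where }P(0)h_0=-B_2(\ev_0,\ev_0),\quad\ell_0h_0=0 .
\]
This includes the normal forms of \cite{Av}. It also allows cross-diffusion and, for the pitchfork, quadratic coupling to the stable modes. In both cases the front is obtained as in \cite{KR}; see also \cite{Av}.

\begin{lemma}\label{l:front}
For small $\mu$ there is a stationary critical front $q$ with positive coefficient, which tends to the bifurcating equilibrium as $\xi\to-\infty$. The function $Q=\ell_*q$ satisfies, uniformly in $\xi$ as $\mu\to0$,
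\[
Q=(\lambda_1\mu/\gamma)^{1/(j-1)}Q_0(\eta_*\xi)(1+o(1)),\qquad|Q'|+|q-Q\ev_*|\le C\sqrt\mu\,Q .
\]
Here $Q_0$ is the Fisher--KPP front solving $Q_0''+2Q_0'+Q_0-Q_0^j=0$. If $j=3$, then $q=Q\ev_*+h_0Q^2+\rmO(\mu Q)$.
\end{lemma}
\begin{proof}
At $c=\mu=0$, the equation $Dq''+cq'+f(q;\mu)=0$ is reversible, and its only imaginary spectrum at the origin is a Jordan block of size two at zero. It has a smooth parameter-dependent center manifold, with coordinates $(Q,Q')$. For $c=c_*$, the stated scaling turns the reduced equation into an $\rmO(\sqrt\mu)$ perturbation of the equation for $Q_0$. Its linear part is exactly $Q''+2Q'+Q$, because $\nu_*$ is a double root.

The orbit $Q_0$ joins a saddle to a sink, so it persists. In the scaled variable $y\ge0$ we have $(e^yQ)''=\rmO(e^{-y/2})$, uniformly in $\mu$. Hence $(e^yQ)'$ converges uniformly to $(e^yQ_0)'$, which has a positive limit at infinity. This gives the positive coefficient and the estimates for $Q$ and $Q'$. Differentiating the graph of the center manifold gives $|q|\le CQ$, $|q'|\le C\sqrt\mu\,Q$ and $|q''|\le C\mu Q$. Thus $f(q;0)=\rmO(\mu Q)$. The stable component of this relation gives the remaining estimates.
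\end{proof}

For $j=3$, replacing $\ev_0$ by $-\ev_0$ gives a front with negative coefficient. In this section and the next, $\tilde u$ is zero or a translate of one of these fronts. We now use the unfiltered decompositions
\[
u=U\ev_*+v,\qquad z=Z\ev_*+y,\qquad U=\ell_*u,\qquad Z=\ell_*z,
\]
and similarly for $\tilde u$. With $\Delta=U-\tilde U$, we have $Z=\Psi\Delta$ and $|v-\tilde v||Z|=|\Delta||y|$ for $0\le t\le T$. By \eqref{e:Y} and Lemma \ref{l:front},
\begin{gather}
\|y\|+\|Z_\xi\|+\|Z-\chi_\delta a\|+\|b-Z\ell_*^T\|\le C_\delta Y,\label{e:st1}\\
(|v|+|\tilde v|)|Z|\le|\Delta||y|+Cr|\tilde UZ| .\label{e:st2}
\end{gather}
For weights (W1) we have $\Psi'\ge\eta_*\Psi/2$. For $\tau\in\{\frac12,1\}$, integration by parts gives the Hardy-type inequality
\begin{equation}\label{e:hardy}
\iint|\Delta|^\tau Z^2\le-\frac{C}{\eta_*}\int_0^T\!\!\int(\Psi^{-\tau})'|Z|^{2+\tau}\le\frac C{\sqrt\mu}\,\big\||\Delta|^\tau Z\big\|\,\|Z_\xi\| .
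\end{equation}

\begin{thm}\label{t:pitch}
In the supercritical pitchfork case, Hypotheses \ref{h:lin} through \ref{h:contr} hold for small $\mu>0$ and every $\beta\ne0$.
\end{thm}
\begin{proof}
We prove \eqref{e:key} for (W1), and for (W2) when $\tilde u=0$. Take $\mcn=\|(|u|+|\tilde u|)z\|$. By \eqref{e:st1} and \eqref{e:st2}, $\mcn\le C\|(|U|+|\tilde U|)Z\|+C_\delta rY$. With $J=(U+\tilde U)Z$, the quadratic part of $F$ is
\begin{equation}\label{e:quad}
B_2(\ev_*,\ev_*)J+2UB_2(\ev_*,y)+2ZB_2(\ev_*,\tilde v)+B_2(v+\tilde v,y).
\end{equation}
Hence $F=B_2(\ev_*,\ev_*)J+\rmO_2(C_\delta rY)$. As $\ell_*B_2(\ev_*,\ev_*)=\rmO(\mu)$, we also have $\ell_*F=\rmO_2(C_\delta rY)$.

The eigenvectors are smooth functions of $(ik-\eta_*)^2$ and $\mu$. Their $k$-derivatives are therefore $\rmO(\delta)$ on the support of $\chi_\delta$, and
\[
b=\ell_*^T\chi_\delta a+\rmO_2(\delta\mcg),\qquad(1-\ev_*\ell_*)z_c=\rmO_2(\delta\mcg).
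\]
In particular, $\langle F,b\rangle=\iint Z\,\ell_*F$ up to negligible terms.

We next compute $y$. For $0\le t\le T$ we have $J=Z^2/\Psi+2\tilde UZ$. The logarithmic derivatives of $\Psi$ and of a nonzero $\tilde U$ are $\rmO(r)$. For $|X|\le1$ it follows that
\[
\|J(\cdot+X)-J\|\le Cr\big(\|Z(\cdot+X)-Z\|+\mcn+S\big)\le C_\delta rY .
\]
Thus $\|\min(1,|p|)J\|\le C_\delta rY$. The symbol $(1-\ev_*\ell_*)\sG(p)B_2(\ev_*,\ev_*)$ is bounded and Lipschitz, with value $h_0+\rmO(\mu)$ at $p=0$. So \eqref{e:split} gives
\[
y=h_0J+\rmO_2\big(\delta\mcg+C_\delta(\sqrt rY+\|z(0)\|)\big).
\]
Insert this and $\tilde v=h_0\tilde U^2+\rmO(\mu|\tilde U|)$ in \eqref{e:quad}. By \eqref{e:st2}, the last term of \eqref{e:quad} and all cubic terms containing $v$, $\tilde v$ or $y$ contribute negligibly. Therefore
\[
\langle F,b\rangle\le-\gamma\iint(U^2+U\tilde U+\tilde U^2)Z^2+C\mu\iint(|\Delta|+|\tilde U|)Z^2+\text{negligible terms}.
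\]

It remains to show that the second term is negligible. For (W2) it is at most $C\mu rTS^2\le Cr^2S^2$. For (W1), the part with $\Delta$ is at most $C_\delta\sqrt\mu\,Y^2$, by \eqref{e:hardy}. The same bound holds for the part with $\tilde U$, by rescaling the Poincar\'e inequality $\int Q_0\zeta^2\le C\int(Q_0^2\zeta^2+|\zeta'|^2)$.
\end{proof}

\begin{corollary}
Theorem \ref{t:main}a) holds for the supercritical pitchfork bifurcation. The sign of $\alpha(u_0)$ decides which of the two stable states invades.
\end{corollary}

\section{Transcritical and saddle-node bifurcations}\label{s:trans}
Near a saddle-node bifurcation with parameter $\tilde\mu$, the equilibria form a smooth curve $u_e(\mu)$, with $\tilde\mu=\mu^2$. We orient it so that $u_e(\mu)$ is unstable for $\mu>0$. Then $u-u_e(\mu)$ solves a system with a transcritical bifurcation, so it suffices to treat that case. Some sign condition on the data is needed, since negative solutions of $u_t=u_{xx}+\mu u-u^2$ blow up.

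\begin{thm}\label{t:trans}
In the transcritical case, let $\phi\in C_c(\R,\R^n)$ satisfy $\ell_0\phi\ge0$ and $\ell_0\phi\not\equiv0$. For $0<\mu<\mu_0(\phi)$, the solution with datum $\mu\phi(\sqrt\mu\,x)$ is global. It satisfies \eqref{e:conv} for some $\alpha>0$, where the $q_\beta$ are the translates of the front of Lemma \ref{l:front}.
\end{thm}
\begin{proof}
Write $U_-=\max(-U,0)$. We replace $N(u)$ by $N(u)+2(\ell_*u+r\mu)_-^2\,\ev_*$, and show at the end that the solution never enters the region where the two differ.

\emph{Step 1: dissipation.} Use (W1), and take $\mcn=\|(|u|+|\tilde u|)^{1/2}z\|$. Then $\|F\|\le C\sqrt r\,\mcn$. By \eqref{e:st1} and \eqref{e:st2}, up to negligible terms,
\[
\langle F,b\rangle=\iint Z\,\ell_*F,\qquad\mcn^2\le C\iint(|U|+\tilde U)Z^2 ,
\]
and we may replace $\ell_*N(u)$ by
\[
-U^2+2(U+r\mu)_-^2=-U|U|+\rmO\big(\sqrt{r\mu}\,U_-^{3/2}\big).
\]
Since $\tilde U\ge0$, we have $U_-\le|\Delta|$. By \eqref{e:hardy} with $\tau=\frac12$, the last term contributes at most $C_\delta\sqrt r\,Y^2$. Finally,
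\[
(U|U|-\tilde U|\tilde U|)\Delta\ge\tfrac12(|U|+\tilde U)\Delta^2 .
\]
This proves \eqref{e:key}. Lemma \ref{l:energy} applies, since it uses only $|F|\le C(|u|+|\tilde u|)|z|$. We fix $\delta$ and $r$ accordingly.

\emph{Step 2: rescaling.} Replace $u$ by $\mu^{-1}u(x/\sqrt\mu,t/\mu)$. The semigroup now has symbol
\[
\hat G_\mu=\exp t\big(-k^2D+f_u(0;\mu)/\mu\big).
\]
It satisfies $|\hat G_\mu|\le Ce^{Ct-ctk^2}$ and $|\partial_k\hat G_\mu|\le Ct|k|e^{Ct-ctk^2}$. For $t>0$ it converges to $e^{t(\lambda_1-d_0k^2)}\ev_0\ell_0$ as $\mu\to0$. By the inequality $\|G\|_{L^1}^2\le C\|\hat G\|\|\partial_k\hat G\|$, the kernels are bounded in $L^1$ for bounded $t$, and converge in $L^1$ for $t>0$.

Duhamel's formula and Gronwall's inequality now give $u=U^0\ev_0+o(1)$ as $\mu\to0$. This is uniform in $x$, on compact subsets of $\{t>0\}$, and for uniformly bounded data. Here
\begin{equation}\label{e:KPP}
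U^0_t=d_0U^0_{xx}+\lambda_1U^0-(U^0)^2+2(U^0+r)_-^2,\qquad U^0(0)=\ell_0u_0 .
\end{equation}
Solutions of \eqref{e:KPP} obey a universal bound at $t=1$. Iterating over unit time intervals, we obtain for each $r_0$ a bound $|u|\le M$, uniform in $t$ and in small $\mu$. We enlarge $M$ so that it also bounds the rescaled front. Inequality \eqref{e:diss} survives the rescaling with the same $C_0$ and with $R_0=\rmO(1)$. So Hypotheses \ref{h:lin} through \ref{h:contr} hold for $\beta>0$, and Remark \ref{r:unif} applies uniformly in $\mu$.

\emph{Step 3: positivity of $\alpha$.} By Step 2, \eqref{e:Fdom} and the uniform tail bound in Proposition \ref{p:decay}, $\alpha(\phi)$ converges as $\mu\to0$ to the coefficient $\alpha^0(\ell_0\phi)$ of \eqref{e:KPP}. That equation is itself one of the rescaled systems, with $n=1$, so Section \ref{s:sel} applies to it. By the scalar comparison principle and Proposition \ref{p:inter}, $\alpha^0$ is monotone in the datum. Hence $\alpha^0(\ell_0\phi)\ge\alpha^0(\eps\ell_0\phi)>0$ for small $\eps$, by \eqref{e:small}. Thus \eqref{e:conv} holds for the modified system. The same applies to the datum $\phi(-x)$.

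\emph{Step 4: removing the modification.} We must show that $U=\ell_*u\ge-r$. By Proposition \ref{p:inter} and Step 3, there are $T_0,L,m_0>0$, independent of $\mu$, such that for $t\ge T_0$
\[
|U|<r\ \text{ if }|x|\ge\sigma(t)+L,\qquad U\ge m_0\ \text{ if }L\le|x|-\sigma(t)\le L+1 .
\]
For $t\le T_0+1$, the bound $U>-r$ follows from Step 2 and $U^0\ge0$. Near $t=0$ we also use that $\ell_*G_\mu(t)*\phi\to\ell_0\phi$ uniformly as $(t,\mu)\to0$. This holds for smooth $\phi$ by dominated convergence in Fourier space, and then for $\phi\in C_c$ by density.

It remains to consider $\Omega=\{t\ge T_0,\ |x|\le\sigma(t)+L+1\}$. Choose $0<m_1<\min(m_0,\lambda_1)$ with $U^0>m_1$ on $\Omega\cap\{t\le T_0+1\}$. Suppose that $U$ reaches $m_1$ in $\Omega$ along a sequence $\mu\to0$. The first point where it does so has $t\ge T_0+1$ and $|x|\le\sigma(t)+L$. Translate this point to the origin. By Step 2, a subsequence converges to a solution of \eqref{e:KPP} which equals $m_1$ at the origin and is at least $m_1$ in a backward neighborhood of it. This is impossible, because $\lambda_1m_1-m_1^2>0$. Hence $U>m_1$ in $\Omega$ for small $\mu$.
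\end{proof}

This completes the proof of Theorem \ref{t:main}.

\section{The Swift--Hohenberg equation}\label{s:SH}
No smallness assumption is needed for
\begin{equation}\label{e:SH}
u_t=-(1+\partial_x^2)^2u+\mu u-u^3 .
\end{equation}
Define positive numbers $\eta_*,c_*,k_*,\omega_*$ by
\[
\mu=4\eta_*^2+24\eta_*^4,\qquad c_*=8\eta_*+32\eta_*^3,\qquad k_*^2=1+3\eta_*^2,\qquad\omega_*=8\eta_*k_*^3 .
\]

\begin{thm}\label{t:SH}
For every $\mu>0$, all conclusions of Theorem \ref{t:sel} hold for \eqref{e:SH}, with $\mcb=\mathcal X$. Every local limit of the front as $\xi\to-\infty$ is a nonzero steady state with period $2\pi c_*/\omega_*$.
\end{thm}
\begin{proof}
A direct calculation gives $\Re\mcl(k)=-(k^2-k_*^2)^2$, $\mcl(k_*)=i\omega_*$ and $\mcl'(\pm k_*)=0$. This is Hypothesis \ref{h:lin}.

Bounded data give uniformly bounded solutions, as is well known. Indeed, $E=\int\psi_1(x-x_0)^2u^2\,dx$ satisfies $E'\le C-E$. The equation smooths uniformly local $L^2$ data into $L^\infty$, because the square of the linear rate $t^{-1/8}$ is integrable.

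Conjugating $\mcl$ by $\psi_R(\xi-\xi_0)$ adds two terms. One is $\rmO(R^{-1})$ times the operator with symbol $\mcl'(k)$, a cubic polynomial divisible by $k^2-k_*^2$. The other is a second-order operator with coefficients $\rmO(R^{-2})$. Moreover, $u^2+u\tilde u+\tilde u^2\ge0$. After one integration by parts we obtain, for any two bounded solutions and large $R$,
\[
\frac d{dt}\|z(t)\|^2+\|(\partial_\xi^2+k_*^2)z(t)\|^2\le CR^{-2}\|z(t)\|^2 .
\]
Choosing $ae^{ik_*\xi}=\chi(k)z$ in the definition of $\mcd$ shows that $\mcd(z)\le C\|(\partial_\xi^2+k_*^2)z\|^2$. Hence every pair is dissipative, and Hypotheses \ref{h:diss} and \ref{h:contr} hold for all $r_0$ and $\beta$.

For the wake, consider the front in the laboratory frame. The density $\mathfrak e=\frac12(u_{xx}+u)^2-\frac\mu2u^2+\frac14u^4$ satisfies $\mathfrak e_t+u_t^2=\mathfrak j_x$, where $\mathfrak j$ is a quadratic form in $u$ and its derivatives. Integrate over bounded pieces of the cylinder used in Proposition \ref{p:wake}. The boundary terms are bounded, so $u_t$ is square integrable. All limits are therefore steady, with period $2\pi c_*/\omega_*$. If one limit were zero, the boundary terms would tend to zero along a sequence. Then $u_t\equiv0$, and the front would vanish.
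\end{proof}

\end{document}
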